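# Concordance of positive alternating knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Concordant positive knots are conjectured to be isotopic. We prove this for all positive knots that are alternating, and in the topological category: the prime ones are linearly independent in the concordance group. More generally, non-fibered hyperbolic homogeneous knots with anisotropic Alexander module satisfy only the obvious concordance relations, even modulo all fibered knots. Along the way we show that the commutator subgroup of every alternating knot group is residually torsion-free nilpotent.

## 1 Introduction and motivation

### 1.1 From the signature to concordance

Stoimenow [St1] studied the conjecture that the signature $\sigma$ of a positive knot tends to infinity with its genus $g$. One motivation was that $\sigma$, unlike the invariants from Floer and Khovanov homology, obstructs topological concordance. Baader, Dehornoy and Liechti [BDL] proved the conjecture with a linear bound (see also [GrL]). They deduced that a topological concordance class contains only finitely many positive knots. More is expected.

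**Conjecture 1.1.** *Concordant positive knots are isotopic.*

For smooth concordance this is a question of Baker [Ba]. Boninger [Bo] states it as a conjecture and credits it to Stoimenow [St2].

Litherland [Li] proved the linear independence of torus knots. For fibered positive knots, the smooth conjecture would follow from the slice-ribbon conjecture, by work of Casson–Gordon, Miyazaki and Baker [CG, Miy, Ba]; see also [AR]. When $\sigma\ge 2g-2$, concordant positive knots have the same rational Alexander module [St2, Bo]. That module does not distinguish an odd pretzel knot from its mutants, and particular families of these were separated by Casson–Gordon invariants [KL2].

### 1.2 Statement of main results

Knots are oriented, and $-K$ is the mirror image of $K$ with reversed orientation. *Slice* and *concordant* refer to the topological, locally flat category. Our results therefore also hold for smooth concordance.

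**Theorem 1.2.** *The prime positive alternating knots are linearly independent in the concordance group. In particular, concordant positive alternating knots are isotopic.*

Theorem 1.2 follows from a statement about Cromwell's homogeneous knots [Cr], which include all positive knots and all alternating knots. Call a knot *anisotropic* if its rational Alexander module has no non-zero submodule on which Milnor's intersection form vanishes. This holds if $|\sigma|=2g$, and also if the Alexander polynomial is irreducible.

**Theorem 1.3 (Main result).** *Let $K_1,\dots,K_m$ be homogeneous, hyperbolic, anisotropic and non-fibered, and let $K_0$ be any fibered knot, possibly trivial. If $K_0\# K_1\#\cdots\# K_m$ is slice, then $K_1,\dots,K_m$ can be grouped into pairs of the form $K,-K$.*

We will also need the following result. Mayland and Murasugi [MM] proved it when the leading Alexander coefficient is a prime power, and Johnson [Jo] proved it for two-bridge knots.

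**Theorem 1.4.** *If $K$ is alternating, or homogeneous and hyperbolic, then the commutator subgroup of its group is residually torsion-free nilpotent.*

### 1.3 Overview of the proof

We use homology over a skew field of formal series, built from a residually nilpotent quotient of the group of the infinite cyclic cover of the slice disc exterior. As in Cochran–Orr–Teichner [COT], the disc determines a Lagrangian subspace. We study the supports of its elements.

Since $K_1$ is not fibered, the action of its meridian on this homology has poles. These must cancel against the contribution of another lifted knot exterior. Comparing lowest terms shows that two lifted exteriors have a non-abelian common stabilizer (Section 7). An irreducibility result (Section 5) then forces their groups to coincide.

The knot groups must survive in the quotient. Section 4 embeds their commutator subgroups in their own Malcev completions. Section 6 shows that the disc kills nothing further, and this is where the signature enters.

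The use of orders to produce infinite cycles is related to Mineyev's work [Min]. The support lemma of Section 3 adapts the counting behind Dunwoody's tracks [Du], and its conclusion resembles Jaikin-Zapirain's $L^2$-subgroup rigidity [JZ].

## 2 General preliminaries

### 2.1 Homogeneous knots

Let $K$ be a non-trivial homogeneous knot with exterior $X$ and group $\pi$. Let $G$ be the kernel of the abelianization $\deg\colon\pi\to\mathbb Z$. Let $S$ be the Seifert surface of a homogeneous diagram, $g$ its genus, $F=\pi_1S$ and $U=\pi_1(X\setminus S)$. The base point lies on $\partial S$, so the meridian $t$ commutes with the longitude $\gamma\in F$. Then
$$G=\cdots *_{F_{-1}}U_{-1}*_{F_0}U_0*_{F_1}U_1*_{F_2}\cdots,\qquad F_j=t^jFt^{-j},\quad U_j=t^jUt^{-j}.$$
We write $G_{[i,j]}=\langle U_i,\dots,U_j\rangle$, and use three known facts.

**(H1)** $F$ and $U$ are free of rank $2g$, and the Seifert matrix is non-singular. The knot is fibered if and only if $\Delta_K$ is monic [Cr].

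**(H2)** $F$ is a free factor of the finite index subgroup $F[U,U]$ of $U$ [MM].

**(H3)** The coefficients of the determinant, in $\mathbb Z[U^{ab}]$, of the Fox Jacobian of $F\to U$ have no common factor.

The determinant in (H3) is the Euler characteristic of sutured Floer homology [FJR]. For special alternating diagrams its non-zero coefficients are $\pm1$ [JKR]. In general $S$ is a Murasugi sum of such surfaces. The Jacobian of a Murasugi sum is block triangular, with diagonal blocks that specialize to the Jacobians of the summands. So its determinant is again non-zero modulo every prime.

By (H1) and $\Delta_K(1)=\pm1$, the groups $G_{[i,j]}$ have torsion-free first homology and trivial second homology. They and $G$ all have rational first homology $V=H_1(S;\mathbb Q)$. By Stallings' theorem [Sta] they have the same Malcev completion as $F$. Thus $G$ maps to the completion $\mathbb Q[[F]]$ at the augmentation ideal, a free power series ring, and each $F_j$ and $U_j$ injects. Let $\bar G$ be the image of $G$.

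### 2.2 Series

Fix a residually torsion-free nilpotent group, filtered by its rational lower central series. For a subgroup $L$, write $L=L_{(1)}\supset L_{(2)}\supset\cdots$ for the induced filtration. Ordering the successive quotients gives a bi-invariant order.

A set is *ascending* if it lies in a translate of a monoid generated by finitely many positive elements. It is *descending* if it is ascending for the reversed order. Both classes are closed under subsets, finite unions and products. An ascending set is well-ordered and meets a descending set in finitely many points. For large $k$ it maps finite-to-one to $L/L_{(k)}$. See [Pa] for these properties of ordered groups.

Let $\mathbb KL=\mathbb K^+L$ be the ring of series $\sum_{h\in L}x_hh$ with $x_h\in\mathbb Q$ and ascending support. Define $\mathbb K^-L$ using descending supports.

These rings are skew fields. Indeed, by Higman's lemma, there are finitely many subword-minimal words $w$ in the generators of a monoid $M$ with $hw>1$. The positive elements of $hM$ lie in the monoid generated by these $hw$ and by the conjugates of the generators by suffixes of these $w$. So the usual geometric series has ascending support.

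Let $\mathcal DL$ be the skew field generated by $\mathbb QL$ in $\mathbb KL$. It is independent of the order [Hu], so automorphisms of $L$ and the involution $h\mapsto h^{-1}$ extend to it. It is the Ore field of the crossed product $\mathcal DL_{(k)}*L/L_{(k)}$. This subring consists of the elements of $\mathcal DL$ whose support meets finitely many cosets of $L_{(k)}$. If $C\le L$ has finite index, then $\mathcal DL=\mathcal DC\otimes_{\mathbb QC}\mathbb QL$.

**Lemma 2.1.** *For $C\le L$, multiplication $\mathcal DL\otimes_{\mathcal DC}\mathbb KC\to\mathbb KL$ is injective. In particular $\mathcal DL\cap\mathbb KC=\mathcal DC$.*

*Proof.* Suppose $\sum u_i\beta_i=0$. Choose $k$ so that the supports of the $\beta_i$ map finite-to-one to $L/L_{(k)}$. Clearing denominators on the left, assume $u_i\in\mathcal DL_{(k)}*L/L_{(k)}$.

This ring is a free right module over $\mathcal DC_{(k)}*C/C_{(k)}$. A basis consists of the products $he$, where $h$ runs over representatives of $L/CL_{(k)}$ and $e$ over a basis of $\mathcal DL_{(k)}$ over $\mathcal DC_{(k)}$. Write $u_i=\sum he\,u_{i,h,e}$. Viewed as a series over $C/C_{(k)}$, each $\sum_iu_{i,h,e}\beta_i$ has coefficients in $\mathcal DC_{(k)}$. Comparing coefficients shows that each of these series is zero. ∎

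**Lemma 2.2.** *Let $B$ be a matrix over $\mathbb QL$.*

1. *Its rank over $\mathcal D(L/L_{(k)})$ is non-decreasing in $k$, and equals its rank over $\mathcal DL$ for large $k$.*
2. *Suppose $B$ is square with invertible augmentation. Let $y=b+b'B^{-1}b''$, where $b,b',b''$ are a scalar, a row and a column over $\mathbb QL$. Let $y_k$ be the value of this expression in $\mathcal D(L/L_{(k)})$. If $y\in\mathcal DL_{(2)}*L/L_{(2)}$, then $y_2\in\mathbb Q[L/L_{(2)}]$.*

*Proof.* For large $k$, the finitely many series used to diagonalize $B$ project to series over $L/L_{(k)}$. This gives the equality of ranks. In (2) it also gives, for large $k$, an equation $dy_k=e$ in which $e$ lies in the group ring and $0\ne d\in\mathbb Q[L_{(2)}/L_{(k)}]$.

Restrict to a finitely generated subgroup of $L/L_{(k)}$ containing all supports. Repeatedly divide by a primitive element $z$ of the last non-trivial term of the filtration. At each step, the $(z-1)$-adic valuation has the next Ore field as its residue field. So ranks cannot increase.

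In (2), the value of $y$ is integral for each of these valuations. After dividing $d$ and $e$ by the largest power of $z-1$ that divides $d$, the equation passes to the quotient. In $L/L_{(2)}$, the element $d$ is a non-zero scalar. ∎

### 2.3 Homology

Let $I_L$ be the augmentation ideal, and put $da=1\otimes(a-1)\in\mathcal DL\otimes_L I_L$. We abbreviate
$$\mathcal H(L)=H_1(L;\mathcal DL)=\ker(\mathcal DL\otimes_L I_L\to\mathcal DL).$$
This space is spanned by the *lines*
$$z(a,b)=(1-a)^{-1}da-(1-b)^{-1}db,\qquad a,b\in L\setminus\{1\}.$$
For a non-trivial free group its dimension is the rank minus one.

On a free $L$-space, chains with coefficients in $\mathbb K^\pm L$ are infinite rational chains, which we call *ascending* or *descending*. A cochain with values in $\mathbb KL$ is the same as a rational cochain with descending support on each orbit of simplices. Such a cochain pairs with an ascending chain by a finite sum.

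Return to the knot $K$. By Lemma 2.2, the inclusions of $F_j$ and $F_{j+1}$ in $U_j$ are homology equivalences over $\mathcal D\bar G$. So each $w\in G$ has unique coordinates
$$dw=\sum_s y_s(w)\,ds\quad\text{in }\mathcal D\bar G\otimes_GI_G,$$
where $s$ runs over a basis of $F$. They are given by expressions as in Lemma 2.2(2). Evaluated in $\mathbb Q[[F]]$, these expressions are the Fox derivatives of the image of $w$.

**Lemma 2.3.** *The coordinates $y(w)$ depend only on the image of $w$ in $\bar G$. If $G=\bar G$ and $a,b\in G$ do not commute, then $z(a,b)\neq0$.*

*Proof.* The completed group ring of $\bar G/\bar G_{(k)}$ is a Noetherian domain containing the group ring. So an expression vanishes there exactly when it vanishes in $\mathcal D(\bar G/\bar G_{(k)})$. If $w$ dies in $\bar G$, then $y(w)$ vanishes for all $k$, and so $y(w)=0$.

Suppose $z(a,b)=0$, and let $c=[a,b]\in G_{(k)}\setminus G_{(k+1)}$. Then $dc=(1-c)(1-a)^{-1}da$. By Lemma 2.2(1), $da$ and $dc$ remain dependent over $\mathcal D(G/G_{(k)})$. There $da$ has non-zero boundary and $dc$ is a cycle, so $dc=0$. But $c$ has a non-zero Fox derivative in degree $k-1$, and this degree survives in the quotient. ∎

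## 3 The support lemma

Let $C_i$, $i\in\mathcal I$, be subgroups of $L$, let $C=C_1$, and put
$$P=\ker\Big(\bigoplus_i\mathcal DL\otimes_{\mathcal DC_i}\mathcal H(C_i)\to\mathcal H(L)\Big).$$
The *support* of $P$ in $C$ is the smallest subspace $Z\subset\mathcal H(C)$ such that the first components of all elements of $P$ lie in $\mathcal DL\otimes Z$.

Let $\Delta$ be the full simplex on $L\times\mathcal I$. Its *sheets* are the subsimplices on the sets $hC_i\times\{i\}$. Let $Y$ be the sheet on $C\times\{1\}$. The space $P^+=\mathbb KL\otimes P$ consists of the classes of ascending cycles on the sheets that bound ascending chains in $\Delta$.

**Lemma 3.1 (Support lemma).** *The restrictions to $Y$ of the elements of $P^+$ form the space $\mathbb KC\otimes Z$, and $Z$ is spanned by lines.*

*Proof.* The restrictions form a $\mathbb KC$-subspace. A $\mathbb KC$-linear functional kills it exactly when its $\mathbb KL$-linear extension kills the first components of $P$. By Lemma 2.1, this means that the functional kills $Z$. The first claim follows.

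Choose an $L$-invariant set $E$ of edges whose orbits form a basis of the first homology of $\Delta$ relative to the sheets, over $\mathbb KL$. A descending cocycle vanishing on the sheets can take any descending values on $E$, and these values determine it.

For a sheet $Y'$, let $\mathcal F(Y')$ consist of the functions $f$ on the vertices such that $\delta f$ is descending and vanishes on $E$ and on all sheets other than $Y'$. Write $v\sim_{Y'}v'$ if all these functions agree at $v$ and $v'$. Each sheet other than $Y'$ lies in one equivalence class. Call a triangle a *$Y'$-tripod* if its vertices are pairwise inequivalent.

**Sublemma 3.2.** *A triangle is a tripod for at most one sheet.*

*Proof.* Let $Y'\neq Y''$, $f'\in\mathcal F(Y')$ and $f''\in\mathcal F(Y'')$. Consider the indicator function of
$$\{f'\neq f'(Y'')\}\cap\{f''\neq f''(Y')\}.$$
It is constant on every sheet and zero on $Y'$. Its coboundary is descending and vanishes on $E$. So it is zero. Thus every vertex $v$ satisfies $v\sim_{Y'}Y''$ or $v\sim_{Y''}Y'$, and two of any three vertices satisfy the same alternative. ∎

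Let $C_v\le C$ be the stabilizer of the $\sim_Y$-class of $v$. We show that the images of the $\mathcal H(C_v)$ span $Z$, by comparing annihilators. Let $\beta$ be a descending cocycle on $Y$.

Suppose $\beta$ kills $Z$. Extended by zero to the other sheets, it kills $P^+$, and so it extends to a descending cocycle on $\Delta$. After correcting the values on $E$, this cocycle is $\delta f$ with $f\in\mathcal F(Y)$. The function $x\mapsto f(xv)$ on $C$ is constant on the cosets $xC_v$, and differs from $f|_Y$ by a descending function. Hence $\beta$ kills $\mathcal H(C_v)$.

Conversely, suppose $\beta=\delta w_0$ kills every $\mathcal H(C_v)$. Then it is a coboundary, over $\mathbb KC$, on every $C_v$. Treating each $C$-orbit of classes separately, we obtain a function $w$ on the classes such that $x\mapsto w(xv)-w_0(x)$ is descending for every $v$.

Let $u=\partial\Xi$ represent an element of $P^+$, and let $\Delta_0$ be a cocompact subcomplex carrying $\Xi$. Call a pair of distinct classes *marked* if they are joined by an edge of $\Delta_0\cap Y$ or by an edge of a $Y$-tripod of $\Delta_0$. By the sublemma there are finitely many $C$-orbits of marked pairs. Define a cochain $c$ on $\Delta_0$ to be $\delta w$ on edges joining a marked pair, and zero elsewhere.

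This is a cocycle. On a tripod it equals $\delta w$. On any other triangle, the edges joining distinct classes join the same pair, and their contributions cancel.

It is also descending. The edges over one marked pair lie in the support of some $\delta f$ with $f\in\mathcal F(Y)$. The translates of that pair on which $\delta w\ne0$ form a descending subset of $C$. So the support of $c$ is a finite union of products of descending sets.

Finally, $c$ vanishes on the sheets other than $Y$ and is cohomologous to $\beta$ on $Y\cap\Delta_0$. Therefore $\beta(u|_Y)=c(\partial\Xi)=0$. As $u$ was arbitrary, $\beta$ kills $Z$. ∎

For a subspace $Z\subset\mathcal H(L)$, the group $L$ acts affinely on $(\mathcal DL\otimes I_L)/Z$ by $a\cdot x=ax+da$. Each $a\neq1$ has the unique fixed point $(1-a)^{-1}da$. So $a$ and $b$ have the same fixed point exactly when $z(a,b)\in Z$.

**Lemma 3.3.** *Let $L$ act affinely on a $\mathcal DL$-vector space, with linear part given by scalar multiplication. Suppose the $C_i$ are the stabilizers of points $p_i$ in distinct orbits. Then*
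$$P=\bigoplus_i\mathcal DL\otimes\ker\big(\mathcal H(C_i)\to\mathcal H(L)\big).$$
*If $L$ is free, then $P=0$.*

*Proof.* For a $\mathcal DL$-linear functional $\theta$, let $f(h,i)$ be the coefficient of $1$ in $\theta(h\cdot p_i)$. These functions are constant on sheets, separate distinct sheets, and have descending coboundary.

Let $u=\partial\Xi$ be an ascending cycle on the sheets. Then $f$ is non-constant on only finitely many triangles of $\Xi$. Multiply each triangle by the value of $f$ at its first vertex. The boundary of the result differs from $fu$ by a finite cycle, so $fu$ also bounds.

The bounding cycles over $\mathcal DL$ are spanned by those that use a minimal set of edge orbits. Minimality is preserved by extension of scalars. Normalize such a cycle $u$ so that its part on one orbit is a single edge $e$. Then $fu-f(e)u$ uses fewer orbits, and so is zero. Hence $u$ lies on one sheet, and Lemma 2.1 gives the first claim.

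If $L$ is free, then $\mathcal H(C_i)$ and $\mathcal H(L)$ both consist of ascending cycles in its Cayley tree. So the kernels are zero. ∎

## 4 Residual nilpotence

In this section and the next, $K$ is homogeneous and hyperbolic.

**Lemma 4.1.** *Let $F'$ be $F_j$ or $F_{j+1}$, and let $u\in U_j\setminus F'$. Then $F'\cap uF'u^{-1}$ is cyclic, and each of its elements commutes with an element of $U_j\setminus F'$.*

*Proof.* Let $w=uw'u^{-1}$ with $1\ne w,w'\in F'$. A representation of $F'$ over $\mathbb C[[\epsilon]]$ sending a basis to matrices $\exp(\epsilon M_i)$ extends to the Malcev completion, and so to $U_j$. Thus $w$ and $w'$ have equal traces. Putting $\epsilon=1$, this holds in every finite-dimensional complex representation of $F'$.

Free groups are conjugacy separable, so $w'=f^{-1}wf$ with $f\in F'$. Then $uf^{-1}\notin F'$ commutes with $w$, and $w$ is a proper power in $U_j$. A non-trivial commutator in a free group is not a proper power [Sch], so the intersection is abelian. ∎

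**Proposition 4.2.** *The map $G\to\bar G$ is injective.*

*Proof.* Otherwise, after shifting indices, some $A=G_{[i,-1]}$ injects while $A*_FU$ does not.

We first show that $A\cap U=F$ in $\bar G$. Since $H_1(A*_FU)$ is torsion-free, $A\cap U$ lies in $U'=F[U,U]$. For $w\in A\cap U$, the coordinates $y(w)$ can be computed in either group, by Lemma 2.3. So they are supported in $U'$. As $U'$ has finite index in $U$, the identity $dw=\sum y_s(w)ds$ holds in $\mathbb KU'\otimes I_{U'}$. Extend the basis of $F$ to one of $U'$, using (H2). The Fox derivatives of $w$ with respect to the new generators vanish, and so $w\in F$.

Realize $G$ by a chain of finite graphs and mapping cylinders, and pass to the $\bar G$-cover. Its components over the graphs are *$F_k$-trees* and *$U_k$-trees*. By a *block* we mean a $U_0$-tree or a component over the complex of $A$. Each $F_0$-tree is adjacent to one block of each kind. By the previous paragraph, two blocks share at most one $F_0$-tree.

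Let $p$ be a path in a block, with ends on adjacent $F_0$-trees. There is a unique ascending chain $y(p)$ on the adjacent $F_0$-trees that is homologous to $p$ relative to its ends.

Call a chain on such a tree *rooted* if, up to a finite chain, it is a finite combination of rays of the following kind. Each ray follows the axis of an element that commutes with some element stabilizing the block but not the tree.

**Sublemma 4.3.** *If $y(p)$ lies on finitely many trees, then its part on each tree is rooted.*

*Proof.* We treat an $A$-block; a $U_0$-tree is the case of a single level. For $i\le k\le0$, let $y_k$ be the chain on the $F_k$-trees that is homologous to the part of $p$ below them. Thus $y_i=0$ and $y_0=y(p)$.

If $y_{k+1}$ lies on finitely many trees, then so does $y_k$. Indeed, $y_k$ vanishes next to every $U_k$-tree that meets neither $p$ nor $y_{k+1}$. Moreover, $y_k$ lies next to finitely many components of the part of the block below level $k$. Each of these shares at most one $F_k$-tree with a given $U_k$-tree, because $A$ injects.

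Now argue by increasing $k$, with the components below level $k$ in the role of blocks. In a $U_k$-tree, represent each adjacent tree by the minimal subtree of its stabilizer. There, the images of $y_k$ and $y_{k+1}$ agree up to a finite chain.

Consider the part of $y_{k+1}$ on one tree $T$. Outside a finite set, it lies on the rays of $y_k$ and on the intersections of $T$ with finitely many other $F_{k+1}$-trees. By Lemma 4.1, each such intersection is finite or follows the axis of an element of the required kind. If a ray of $y_k$ eventually lies in $T$, then a power of its element stabilizes $T$. The commuting element lies below level $k$ and outside the stabilizer of the $U_k$-tree, so it does not stabilize $T$. Since $y_{k+1}$ has finite boundary, it is rooted. ∎

The kernel of $A*_FU\to\bar G$ acts freely on the Bass–Serre tree. So there is a closed path $p_1\cdots p_{2r}$ that passes through distinct blocks and distinct $F_0$-trees. By Lemma 2.3, $\sum y(p_l)=0$. Hence $y(p_l)$ can be non-zero only on trees shared by two of these blocks, and the sublemma applies.

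On the tree between $p_1$ and $p_2$, the chains $y(p_1)$ and $-y(p_2)$ agree. Their boundary there is a single point, so they contain a ray. Thus, after conjugation, a non-trivial element of $F$ commutes with an element of $A\setminus F$ and with an element of $U\setminus F$. These two elements do not commute in $A*_FU$. This is impossible, since centralizers of non-trivial elements in a hyperbolic knot group are abelian. ∎

## 5 Invariant subspaces

The group $\pi$ acts semilinearly on $\mathcal H(G)$, with $G$ acting by scalars. We have $\dim\mathcal H(G)=2g-1$. For $G^*\le G$ of finite index, $\mathcal H(G^*)$ is the same space viewed over $\mathcal DG^*$.

**Proposition 5.1.** *Let $\pi^*\le\pi$ have finite index, and put $G^*=G\cap\pi^*$. A non-zero $\pi^*$-invariant subspace $Z\subset\mathcal H(G^*)$ that is spanned by lines equals $\mathcal H(G^*)$.*

*Proof.* Fix $k$, and use a basis of $F_k$ to write cycles as vectors of series on $G$. Translating a basis of $Z$ by a high power of $t$ lying in $\pi^*$ gives a basis supported in $G_{[k,\infty)}$. So $\mathbb KG^*\otimes Z$ is closed under restriction to left cosets of $G_{[k,\infty)}$. The same holds for $G_{(-\infty,k-1]}$, and hence for the intersection $F_k$.

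Let $G_x^*$ denote the stabilizer of a vertex or edge $x$ of the Bass–Serre tree of $G$. Let $Z_e$ be the support in $G^*_e$ given by Lemma 3.1, for the family consisting of $G_e^*$ and the groups $\langle a,b\rangle$ with $z(a,b)\in Z$. The previous paragraph gives
$$Z=\bigoplus_e\mathcal DG^*\otimes Z_e,$$
where $e$ runs over the $G^*$-orbits of edges of level $k$. Each $Z_e$ is spanned by lines.

Let $C_p\le G^*$ be the non-trivial point stabilizers of the affine action determined by $Z$. They are permuted by $\pi^*$. Consider the pairs $(x,p)$ for which $G^*_x\cap C_p$ is non-abelian. By Lemma 3.3, applied to the free groups $G_x^*$,
$$\sum_{(x,p)}\big(\operatorname{rank}(G_x^*\cap C_p)-1\big)\le\dim Z.$$
The sum is over $G^*$-orbits of pairs, with $x$ ranging over the vertices of one level, or over the edges of one level. For edges we have equality, because the $Z_e$ are spanned by lines.

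The pairs therefore form a non-empty forest whose quotient by $\pi^*$ is a finite graph of finitely generated free groups, of Euler characteristic at least zero. So some component has a finitely generated, non-abelian stabilizer with $\chi\geq0$. The compact core of the corresponding cover of $X$ has only toral boundary. By hyperbolicity, this stabilizer has finite index in $\pi$. It fixes some $p$, so $C_p$ has finite index in $G^*$. The lines of $C_p$ then span $\mathcal H(G^*)$. ∎

**Proposition 5.2.** *Let $\mathcal Y$ be a non-empty $\pi$-set. Let $Z_y\subset\mathcal H(G)$, $y\in\mathcal Y$, be an equivariant family of $\mathcal DG_y$-subspaces, each containing a line $z(a,b)$ with $a,b\in G_y$ non-commuting. If*
$$\bigoplus_{y\in G\backslash\mathcal Y}\mathcal DG\otimes_{\mathcal DG_y}Z_y\to\mathcal H(G)$$
*is injective, then $\mathcal Y$ is a single point.*

*Proof.* By Lemma 2.3 the summands are non-zero, so there are finitely many. Each is invariant under a power of $t$. By Proposition 5.1 there is only one, and $\dim Z_y=2g-1$. In particular, some $c\in\pi$ of degree one fixes $y$.

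Choose a basis $z_1=z(a,b),z_2,\dots,z_{2g-1}$ of $Z_y$. There is a finitely generated subgroup $\pi^\circ\le\pi_y$ containing $a,b,c$ such that the matrix of $c$ in this basis has entries in $\mathcal D(G\cap\pi^\circ)$.

Let $\pi^*\supset\pi^\circ$ have finite index in $\pi$. The $\mathcal DG^*$-span of the $z_i$ is $\pi^*$-invariant and contains a non-zero line. By Proposition 5.1 it is $\mathcal H(G^*)$, which has dimension $[G:G^*](2g-1)$. So $\pi^*=\pi$. Finitely generated subgroups of hyperbolic knot groups are separable [Wi, AFW]. Hence $\pi^\circ=\pi$. ∎

## 6 The slice disc exterior

Suppose Theorem 1.3 fails. After cancelling pairs, we may assume that $m\geq1$ and that $K_j\neq-K_i$ for distinct $i,j\ge1$. From now on a subscript $i$ on $X,S,\pi,G,V$ refers to $K_i$.

### 6.1 The Lagrangian

Let $W$ be the exterior of a slice disc. It is a homology circle with
$$\partial W=X_0\cup X_1\cup\dots\cup X_m.$$
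Here $X_0$ is fibered, and its fiber $S_0$ is the closed fiber of $K_0$ with $m$ discs removed. Put $\Sigma=S_0\cup\dots\cup S_m$.

In the infinite cyclic cover $\tilde W$, the surface $\Sigma$ is null-homologous. The rational homology of $\tilde W$ is finite-dimensional, and $t-1$ is invertible on $H_2(\tilde W;\mathbb Q)$.

Divide $\pi_1\tilde W$ and $\pi_1W$ by the intersection of the rational lower central series of $\pi_1\tilde W$. Call the quotients $Q$ and $\Gamma$, so that $\Gamma/Q=\mathbb Z$. We write $I$ for augmentation ideals and $\lambda$ for the equivariant intersection form of $\Sigma$.

**Lemma 6.1.** *Let $\Bbbk$ be $\mathbb Q$ or $\mathbb Q_p$, and let $E=\Bbbk Q/I^j$ or $\Bbbk[Q/Q_{(k)}]/I^j$. Then $\lambda$ vanishes on the kernel of $H_1(\Sigma;E)\to H_1(Q;E)$.*

*Proof.* The group rings of $\pi_1\tilde W$ and $Q$ agree modulo all powers of $I$, so $H_1(Q;E)=H_1(\tilde W;E)$. The $\Gamma$-modules $E$ and $E^*$ are finite-dimensional and unipotent over $Q$. With these coefficients, $\tilde W$ has finite-dimensional homology and $\Sigma\to\partial\tilde W$ is a homology equivalence.

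Milnor duality [Mil, KL1] identifies $H_2(\tilde W,\partial\tilde W;E)$ with $H^1(\tilde W;E)$. So the kernel is Poincaré dual to the restriction of $H^1(\tilde W;E)$ to $\Sigma$, and likewise for $E^*$. As $\Sigma$ is null-homologous, the two kernels are orthogonal. Each functional $\theta$ on $E$ gives a $Q$-map $E\to E^*$ with $1\mapsto\theta$, and this map carries one kernel into the other. Hence $\theta\circ\lambda$ vanishes on the kernel for all $\theta$. ∎

**Lemma 6.2.** *The kernel $P$ of $H_1(\Sigma;\mathcal DQ)\to\mathcal H(Q)$ satisfies $P=P^\perp$.*

*Proof.* The space $P^\perp$ is dual to the restriction of $H^1(Q;\mathcal DQ)$. It is isotropic, since $\Sigma$ is null-homologous. So $P^\perp\subset P$.

Over the Ore field $\mathcal D(Q/Q_{(k)})$, the corresponding kernel is spanned by the kernel over the group ring. That kernel is isotropic, by Lemma 6.1 and $\bigcap I^j=0$. Now $P$ already dies in a finite complex mapping to $BQ$, so its dimension is a combination of ranks of finite matrices. By Lemma 2.2(1), it has at most half the total dimension. ∎

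### 6.2 The knot groups survive

**Lemma 6.3.** *Let $\mathcal P$ be a finitely generated torsion-free pro-$p$ group, $\Omega=\mathbb F_p[[\mathcal P]]$, and $\gamma\in\mathcal P$. Let $\mathcal R$ be the space of continuous cocycles $c\colon\mathcal P\to\Omega$ with $c(\gamma)=0$. If all $c\in\mathcal R$ take values in $I^2$, then $\mathcal R=0$.*

*Proof.* Assume all $c\in\mathcal R$ take values in $I^n$, with $n\geq2$. We show that they take values in $I^{n+1}$.

Adjoin a free variable $x$ to $\Omega$, and complete the part of degree $k$ in $x$ to $\mathbb F_p[[\mathcal P^{k+1}]]$. Put $x_h=hxh^{-1}$, and extend this notation linearly to subscripts in $\Omega$. Given $c\in\mathcal R$, the formulas $Dh=x_{c(h)}h$ and $Dx=0$ define a derivation.

Then $D^p$ is a derivation too. Write $D^ph=\Psi(h)h$. Identifying $x_{h_1}\cdots x_{h_p}$ with $(h_1,\dots,h_p)$, we see that $\Psi$ is a cocycle with values in $\mathbb F_p[[\mathcal P^p]]$, for the diagonal action, and $\Psi(\gamma)=0$.

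The element $Dh$ has $I$-adic degree at least $n$, and each further application of $D$ adds at least $n-1$. So the image of $\Psi$ under the first projection $\mathcal P^p\to\mathcal P$ takes values in $I^{n+1}$.

Next, $hDh^{-1}=D-x_{c(h)}$ as operators, so $\Psi(h)=D^p-(D-x_{c(h)})^p$. Also $Dx_h=[x_{c(h)},x_h]$. By Jacobson's formula, $\Psi(h)$ equals $x_{c(h)}^p$ modulo commutators. Its image in $\mathbb F_p[[\mathcal P^p/(\mathbb Z/p)]]$ is therefore $c(h)$, placed on the diagonal.

Since $\mathcal P$ is torsion-free, it acts freely on $\mathcal P^p/(\mathbb Z/p)$. So there is a continuous, equivariant, cyclically symmetric map $\mu\colon\mathcal P^p\to\mathcal P$ with $\mu(h,\dots,h)=h$ [RZ, §5.6]. It satisfies $\mu_*\Psi=c$.

Write $\mu(h_1,\dots,h_p)=h_1\nu(h_1^{-1}h_2,\dots,h_1^{-1}h_p)$. Partition $\mathcal P^{p-1}$ into finitely many open sets on which $\nu$ has a constant value $\nu_\alpha$ modulo $I^{n+1}$. Let $\Psi_\alpha$ be the first projection of the corresponding part of $\Psi$. Each $\Psi_\alpha$ belongs to $\mathcal R$, and so takes values in $I^n$. Therefore
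$$c\equiv\sum\Psi_\alpha\nu_\alpha\equiv\sum\Psi_\alpha\equiv0\pmod{I^{n+1}}.\qquad∎$$

**Proposition 6.4.** *For $i\geq1$, the maps $V_i\to H_1(Q;\mathbb Q)$ and $G_i\to Q$ are injective.*

*Proof.* Omit the index $i$. The kernel of the first map is $t$-invariant, and it is isotropic by Lemma 6.1. By anisotropy it is zero.

Let $\mathfrak r$ be the kernel of the map of complete Malcev Lie algebras induced by $G\to Q$. It has no linear terms. Let $\mathfrak r_2\subset\Lambda^2V$ be the space of its quadratic terms. We claim $\mathfrak r_2=0$.

Contraction with the intersection form identifies $\mathfrak r_2$ with a space $\mathcal A$ of self-adjoint endomorphisms of $V$. For $r,r'\in\mathfrak r$, Lemma 6.1 shows that $\lambda(dr,dr')$ vanishes in $\mathbb Q[[Q]]$. The kernel of $\mathbb Q[[F]]\to\mathbb Q[[Q]]$ is the closed ideal generated by $\mathfrak r$. So the quadratic term of $\lambda(dr,dr')$ lies in $\mathfrak r_2$. Up to sign, this term is the product of the two endomorphisms. Thus $\mathcal A$ is an algebra.

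The kernel of the commutator map on $\Lambda^2H_1(\tilde W;\mathbb Q)$ is a quotient of $H_2(\tilde W;\mathbb Q)$ [Sta], and it contains $\mathfrak r_2$. So $t-1$ is invertible on $\mathfrak r_2$. The trace is a $t$-invariant functional, and hence vanishes on $\mathcal A$. So $\mathcal A$ is nilpotent. If $\mathcal A^k\ne0=\mathcal A^{k+1}$, then $\mathcal A^kV$ is a non-zero invariant isotropic subspace. Anisotropy excludes this, and the claim follows.

Choose an odd prime $p$ not dividing the leading coefficient of $\Delta_K$. The edge inclusions in $G$ induce isomorphisms of pro-$p$ completions, so $G$ maps to the pro-$p$ completion $\hat F$. By Proposition 4.2 it injects. It suffices to show that the kernel $N$ of $\hat F\to\mathbb Q_p[[Q]]^\times$ is trivial.

By the claim, $N$ lies in the third term of the lower central series. In particular $\gamma\notin N$. The group $\mathcal P=\hat F/N$ is an inverse limit of compact unipotent $p$-adic groups, so it is torsion-free. A $p$-adic measure on such a group is determined by its integrals of polynomials. So $\mathbb Z_p[[\mathcal P]]$ embeds in $\mathbb Q_p[[Q]]$. Lemma 6.1 now gives $\lambda(dn,dn')=0$ in $\mathbb Z_p[[\mathcal P]]$ for all $n,n'\in N$.

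The classes $dn$ form the group $H_1(S;\Omega)=N/N^p[N,N]$. Poincaré duality identifies it with the space of cocycles $\hat F\to\Omega$ vanishing at $\gamma$. Since $\lambda(dn,dn')=0$, these cocycles all factor through $\mathcal P$. So they form the space $\mathcal R$ of Lemma 6.3. Their values lie in $I^2$, because the Fox derivatives of elements of $N$ do. Hence $\mathcal R=0$, and $N=1$. ∎

## 7 Cancellation of poles

We now call the components of the $\Gamma$-cover of $X_0\sqcup\dots\sqcup X_m$ *sheets*. Those over $X_1,\dots,X_m$ are *hyperbolic*. The stabilizers $\pi_Y\le\Gamma$ and $G_Y\le Q$ of a hyperbolic sheet $Y$ are conjugates of some $\pi_i$ and $G_i$.

The longitudes are non-trivial in $Q$, so $H_1(\Sigma;\mathcal DQ)$ is the orthogonal sum of the $H_1(S_i;\mathcal DQ)$. We identify it with the homology of the sheets. The form $\lambda$ extends to a $\mathbb KQ$-valued pairing of ascending with descending cycles. For cycles on sheets $Y$ and $Y'$, its value is supported on
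$$\{q\in Q: qY'=Y\}.\tag{1}$$
The spaces $P^\pm=\mathbb K^\pm Q\otimes P$ are orthogonal to each other. They consist of the classes that bound ascending, respectively descending, chains in $E\Gamma$.

**Lemma 7.1.** *For distinct hyperbolic sheets $Y,Y'$, the group $G_Y\cap G_{Y'}$ is abelian.*

*Proof.* Fix $Y$. Let $\mathcal Y$ be the set of hyperbolic sheets $Y'\ne Y$ for which the intersection is non-abelian, and suppose it is non-empty. Let $Z_{Y'}\subset\mathcal H(G_Y)$ be the image of $\mathcal H(G_Y\cap G_{Y'})$.

A line $z$ of $G_Y\cap G_{Y'}$ can be placed on either sheet, and $z_Y-z_{Y'}\in P$. Do the same for a line $z'$ of $G_Y\cap G_{Y''}$. Expanding
$$\lambda(z_Y-z_{Y'},\,z'_Y-z'_{Y''})=0\tag{2}$$
and using (1), we find that $\lambda(z_Y,z_Y')$ is supported on $\{q\in G_Y:qY''=Y'\}$.

So different $G_Y$-orbits in $\mathcal Y$ give orthogonal subspaces. By Lemma 2.1, the form on $Z_{Y'}$ takes values in $\mathcal D(G_Y\cap G_{Y'})$. By Proposition 5.1, the $Z_{Y'}$ span $\mathcal H(G_Y)$. Hence the form is non-degenerate on each of them, which gives the injectivity required in Proposition 5.2. Thus $\mathcal Y=\{Y'\}$ and $\pi_Y\subset\pi_{Y'}$. By symmetry, $\pi_Y=\pi_{Y'}$.

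Let $Y$ and $Y'$ lie over $X_i$ and $X_j$. Mostow–Prasad rigidity gives a homeomorphism $h\colon X_j\to X_i$ that preserves $\deg$ and is induced by conjugation by an element of $Q$.

By (2), the intersection forms of the two sheets are negatives of each other. Each is dual to the cup product evaluated on the class of the Seifert surface in the infinite cyclic cover. So $h$ reverses orientation, and $K_j=-K_i$ by [GL]. By our assumption, $i=j$. But then $h$ acts trivially on $V_i\subset H_1(Q;\mathbb Q)$ while reversing its intersection form, which is impossible. ∎

Put $R=Q_{(2)}$. A series is *narrow* if its support meets finitely many cosets of $R$. A chain is narrow if it uses finitely many $R$-orbits of singular simplices.

Fix a sheet $Y$ over $X_1$, and use the notation of Section 2.1 for $K_1$, with $\pi=\pi_Y$. By Proposition 6.4, $R\cap G$ is the commutator subgroup $G'$ of $G$. Put $\Lambda=\mathcal DG'*G/G'$, so that $H_1(G;\Lambda)=\mathcal H(G')$.

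**Lemma 7.2.** *Every class in $\mathcal H(G')$ is the restriction to $Y$ of a narrow cycle in $P^+$, and also of one in $P^-$.*

*Proof.* Apply Lemma 3.1 to $R$ and the stabilizers in $R$ of the sheets, taking one sheet from each $R$-orbit. Sheets over $X_0$ need not be simply connected, but their first homology maps onto that of their stabilizers. So it suffices to show that the support $Z$ in $G'$ is all of $\mathcal H(G')$.

The space $Z$ is $\pi$-invariant and spanned by lines. By Ore localization, narrow cycles span $P$. Moreover, $P$ has non-zero projection to $H_1(S_1;\mathcal DQ)$, since otherwise this summand would lie in $P^\perp=P$. So $Z\neq0$.

Consider the affine action of $G'$ determined by $Z$. Its non-abelian point stabilizers $C_p$ form a non-empty $\pi$-set. Let $M_p$ be the image of $\mathcal H(C_p)$ in $\mathcal H(G')$. By Lemma 3.3, the map
$$\bigoplus_p\mathcal DG'\otimes_{\mathcal DC_p}M_p\to\mathcal H(G')$$
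is injective, where $p$ runs over the $G'$-orbits.

This is a map of $\Lambda$-modules, so it stays injective after tensoring with the Ore field $\mathcal DG$. The result is the hypothesis of Proposition 5.2, for the spaces $Z_p=\mathcal DG_p\cdot M_p$. So there is only one $p$. It is fixed by $G'$, and hence $Z$ contains every line of $G'$. ∎

**Lemma 7.3.** *A narrow ascending cycle $u$ is a finite sum $\sum a_iz_i$, where the $z_i$ are narrow cycles on pairwise distinct sheets and each $a_i\in\mathbb KR$ has lowest term $1$.*

*Proof.* Write $u=\sum\kappa_\tau\tau$, with the simplices $\tau$ in distinct $R$-orbits and $\kappa_\tau\in\mathbb KR$. Choose $\tau$ with $\kappa_\tau\neq0$, translated so that the least element of the support of $\kappa_\tau$ is $1$. Let $Y_1$ be its sheet, and let $\kappa$ be the restriction of $\kappa_\tau$ to the stabilizer of $Y_1$. Put $z_1=u|_{Y_1}$ and $a_1=\kappa_\tau\kappa^{-1}$.

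Then $u-a_1z_1$ uses fewer orbits. It vanishes on $Y_1$, and on every sheet on which $u$ vanishes. The lemma follows by induction. ∎

*Proof of Theorem 1.3.* The orders on $Q$ from Section 2.2 form a compact space on which $t$ acts. Choose a recurrent one. Then any finite set of elements keeps its signs under conjugation by $t^n$, for infinitely many $n>0$.

For $s$ in a basis of $F$, put
$$\zeta_s=ds-(s-1)(\gamma-1)^{-1}d\gamma\in H_1(S;\Lambda).$$

**Sublemma 7.4.** *For some $n>0$, all the series $\lambda(\zeta_s,t^n\zeta_{s'})$ are narrow.*

*Proof.* By Lemma 7.2, choose narrow cycles $u\in P^+$ and $u'\in P^-$ restricting to $\zeta_s$ and $\zeta_{s'}$ on $Y$. Lemma 7.3 and its descending version give
$$u=\sum a_iz_i,\qquad u'=\sum a_j'z_j',$$
with $z_i$ on a sheet $Y_i$ and $z_j'$ on a sheet $Y_j'$. Do this for all pairs $s,s'$.

These data, together with descending chains bounded by the cycles $u'$, involve finitely many monoid generators. Take $n$ such that conjugation by $t^n$ preserves their signs. Then $t^nu'\in P^-$, so
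$$\sum_{i,j}a_i\lambda_{ij}b_j=0,\qquad\lambda_{ij}=\lambda(z_i,t^nz_j'),\tag{3}$$
where each $b_j\in\mathbb KR$ has lowest term $1$. We show that all $\lambda_{ij}$ are narrow, provided $n$ avoids finitely many values.

If $Y_i$ lies over $X_0$, then $\lambda_{ij}$ is narrow, because projection to the fiber preserves narrowness. Discard the finitely many cosets of $R$ met by these series.

Consider a remaining coset met by some $\lambda_{ij}$. Let $q$ be its least element in the union of the supports of the $\lambda_{ij}$. The coefficient of $q$ in (3) is the sum of its coefficients in the $\lambda_{ij}$. So $q$ occurs for two different pairs $(i,j)$ and $(k,l)$. By (1),
$$qt^nY'_j=Y_i,\qquad qt^nY'_l=Y_k.\tag{4}$$
The sheets in each list are distinct, so $Y_i\neq Y_k$. Both sheets are hyperbolic.

For fixed $i,j,k,l$, the elements of $\Gamma$ acting as in (4) form a coset of $E=\pi_{Y_i}\cap\pi_{Y_k}$, and this coset does not depend on $n$. If $E\subset Q$, the coset has a single degree, and we exclude that value of $n$.

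Otherwise $E$ contains an element of non-zero degree. By Lemma 7.1, $E\cap Q$ is abelian. So $E$ is a solvable subgroup of a hyperbolic knot group, and hence is cyclic or peripheral. Thus $E\cap Q$ is trivial or generated by a conjugate of a power of a longitude. In either case it lies in $R$, and (4) determines the coset $Rq$.

So every $\lambda_{ij}$ is narrow. The restrictions $u|_Y$ and $u'|_Y$ are combinations of the $z_i$ and the $z_j'$, with coefficients that are parts of the $a_i$ and the $a_j'$. The sublemma follows. ∎

Since $\gamma-1$ is invertible in $\Lambda$, the module $H_1(S;\Lambda)$ is projective and generated by the $\zeta_s$. For the same reason $\partial S$ is $\Lambda$-acyclic, so $\lambda$ is unimodular on this module. By the sublemma, $t^n\zeta_s\in H_1(S;\Lambda)$ for all $s$. As $t$ commutes with $\gamma$, the coordinates $y(t^nst^{-n})$ lie in $\Lambda$.

By Lemma 2.2(2), their abelianizations lie in $\mathbb Q[G/G']$. They are also fractions over $\mathbb Z[G/G']$ whose denominators are products of translates of the determinant in (H3). By Gauss's lemma, they lie in $\mathbb Z[G/G']$.

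Taking augmentations, we find that $t^n$ acts on $V$ by an integer matrix. So the roots of $\Delta_{K_1}$ are algebraic integers. As $\Delta_{K_1}(1)=\pm1$, this polynomial is monic. By (H1), $K_1$ is fibered. This contradiction proves the theorem. ∎

## 8 Applications

### 8.1 Proofs of Theorems 1.2 and 1.4

*Proof of Theorem 1.2.* Positive alternating knots are special alternating [Na], so they satisfy $\sigma=2g$ [Mu]. An invariant isotropic subspace of $V$ is also isotropic for the symmetrized Seifert form, which is definite. Hence these knots are anisotropic.

A prime one is a torus knot $T(2,2k+1)$ or is hyperbolic [Me], and it is fibered only in the first case [Cr]. Given a linear relation among them, collect the torus knots into $K_0$. By Theorem 1.3, the remaining summands pair off as $K,-K$. A non-trivial positive knot is not the inverse of a positive knot, by its signature. So each hyperbolic knot has coefficient zero. The torus knots are independent, by their Tristram–Levine signatures [Li].

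The last assertion follows because the prime factors of a special alternating knot are special alternating [Me]. ∎

*Proof of Theorem 1.4.* The hyperbolic case is Proposition 4.2. The prime factors of an alternating knot are alternating, and each is hyperbolic or a torus knot [Me]. Torus knots have free commutator subgroups. The commutator subgroup of a connected sum is the free product of those of the summands, and free products preserve residual torsion-free nilpotence. ∎

### 8.2 Other positive knots

Boninger [Bo] showed that positive knots with $\sigma\geq2g-2$ are anisotropic. The argument of Section 8.1 therefore gives the following.

**Corollary 8.1.** *Consider the non-fibered hyperbolic positive knots that satisfy $\sigma\geq2g-2$ or have irreducible Alexander polynomial. They are linearly independent in the quotient of the concordance group by the subgroup generated by all fibered knots.*

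We have not proved Conjecture 1.1 for all positive knots. The argument does not treat satellites or distinguish fibered knots from each other, and Proposition 6.4 needs anisotropy. Boninger conjectures that every positive knot is anisotropic. If so, Corollary 8.1 holds for all non-fibered hyperbolic positive knots.
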